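# Wandering sets of minimal circle diffeomorphisms and sharpness of the Katok–Herman theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Katok and Herman, a minimal diffeomorphism of the circle whose derivative has bounded variation is ergodic for the Lebesgue measure. Counterexamples are known in class $C^1$. Our first result gives, for every irrational rotation number, a minimal diffeomorphism which is of class $C^{1+\tau}$ for every $\tau<1$ and is not ergodic: the iterates of some Cantor set are pairwise disjoint and cover almost all of the circle. This extends to actions of $\mathbf Z^d$, with $\tau<1/d$. Our second result shows that, for suitable rotation numbers, the derivative of such a diffeomorphism can have any modulus of continuity weaker than the Lipschitz one. Consequently, minimality implies ergodicity in class $C^{1+\omega}$ if and only if $\omega(t)=O(t)$.

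## 1. Introduction

An irrational rotation of the circle $\mathbf T=\mathbf R/\mathbf Z$ is indecomposable in two senses. It is *minimal*, that is, all its orbits are dense. It is also *ergodic*, that is, every invariant Borel set has Lebesgue measure $0$ or $1$. Both notions make sense for an arbitrary diffeomorphism. In all that follows, diffeomorphisms preserve the orientation and are at least of class $C^1$, smooth means $C^\infty$, and $\lambda$ is the Lebesgue measure.

Let $f$ be a diffeomorphism of $\mathbf T$ with irrational rotation number, whose derivative $Df$ has bounded variation. Denjoy [4] proved in 1932 that $f$ is minimal. Its ergodicity was established by Katok (see Chapter 3 of [3]) and, independently, by Herman [9]. To discuss how much regularity these two theorems require, we use the following scale.

**Definition 1.1.** *A modulus is a continuous non-decreasing function $\omega:[0,+\infty)\to[0,+\infty)$, vanishing exactly at $0$, such that $\omega(t)/t$ is non-increasing. For a function $\varphi$ on an interval, put*
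$$[\varphi]_\omega=\sup_{x\ne y}\frac{|\varphi(x)-\varphi(y)|}{\omega(|x-y|)}.$$
*Functions on $\mathbf T$ are viewed as periodic functions on $\mathbf R$. A diffeomorphism $f$ is of class $C^{1+\omega}$ if $[Df]_\omega$ is finite. When $\omega(t)=t^\tau$, we write $C^{1+\tau}$.*

Much is known about the first theorem. Denjoy gave non-minimal examples of class $C^1$. Herman [9] obtained examples with modulus $t(\log 1/t)^{1+\varepsilon}$, for every irrational rotation number. For free actions of $\mathbf Z^d$, Deroin, Kleptsyn and Navas [5] showed that the critical Hölder exponent is $1/d$. Subsequently, Kim and Koberda [10] related the existence of non-minimal examples to the integrability of $\omega^{-d}$ near $0$.

These examples have wandering intervals, so they fail to be ergodic for a trivial reason. The real question about the second theorem is whether a *minimal* diffeomorphism has to be ergodic. Oliveira and da Rocha [14] answered it negatively in class $C^1$. Kodama and Matsumoto [11] then showed that a minimal $C^1$ diffeomorphism, with any prescribed irrational rotation number, can even have a fundamental domain, in the following sense.

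**Definition 1.2.** *A Borel set $A$ is wandering for $f$ if the sets $f^n(A)$, $n\in\mathbf Z$, are pairwise disjoint. It is a fundamental domain if, in addition, their union has full measure.*

A diffeomorphism with a fundamental domain is as far from ergodic as possible, since each Borel subset of that domain generates its own invariant set.

To the best of our knowledge, the problem has remained open between these $C^1$ examples and the theorem of Katok and Herman: no minimal non-ergodic diffeomorphism with Hölder derivative was known. We refer to [6, 12, 13] for this circle of questions.

Our first result, Theorem 2.1, solves it in every class $C^{1+\tau}$ with $\tau<1$, for every irrational rotation number. Our second result, Theorem 2.2, allows us to determine all the moduli for which minimality implies ergodicity.

## 2. Results

An *action* of $\mathbf Z^d$ is a family $f=(f^n)_{n\in\mathbf Z^d}$ of diffeomorphisms of $\mathbf T$ with $f^{n+m}=f^n\circ f^m$. Its *generators* are $f^{e_1},\dots,f^{e_d}$, where $(e_j)$ is the canonical basis. For $d=1$, we identify an action with its generator. The definitions of Section 1 extend to actions in the obvious way. Set
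$$\operatorname{dist}_1(f,g)=\max_j\,\sup_{x}\Big(\operatorname{dist}\big(f^{e_j}(x),g^{e_j}(x)\big)+|Df^{e_j}(x)-Dg^{e_j}(x)|\Big),$$
$$\operatorname{dist}_\omega(f,g)=\operatorname{dist}_1(f,g)+\max_j\,[Df^{e_j}-Dg^{e_j}]_\omega .$$

**Theorem 2.1.** *Let $d\ge1$ and let $1,\alpha_1,\dots,\alpha_d$ be real numbers linearly independent over $\mathbf Q$. Let $\omega$ be a modulus such that*
$$\int_0^1\frac{dt}{\omega(t)^d}<+\infty. \tag{2.1}$$
*Then there exists a minimal action of $\mathbf Z^d$ of class $C^{1+\omega}$, whose generators have rotation numbers $\alpha_1,\dots,\alpha_d$, and which admits a Cantor set as a fundamental domain. It can be chosen arbitrarily close, for $\operatorname{dist}_\omega$, to the corresponding action by rotations.*

For $d=1$ we may take $\omega(t)=t(\log 1/t)^{1+\varepsilon}$ near $0$. Thus every irrational number is the rotation number of a minimal non-ergodic diffeomorphism which is of class $C^{1+\tau}$ for all $\tau<1$. For general $d$, we reach all exponents $\tau<1/d$.

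When the rotation number is not prescribed, condition (2.1) can be replaced by the weakest possible one.

**Theorem 2.2.** *Let $\omega$ be a modulus such that $\omega(t)/t$ tends to infinity as $t$ tends to $0$. Then there exists a minimal diffeomorphism of class $C^{1+\omega}$ which admits a Cantor set as a fundamental domain. It can be chosen arbitrarily close, for $\operatorname{dist}_\omega$, to any given rotation.*

**Corollary 2.3.** *For a modulus $\omega$, the following assertions are equivalent.*

*(i) Every minimal diffeomorphism of class $C^{1+\omega}$ is ergodic.*

*(ii) No minimal diffeomorphism of class $C^{1+\omega}$ has a wandering set of positive measure.*

*(iii) We have $\omega(t)=O(t)$ as $t$ tends to $0$.*

We do not determine the optimal modulus for an individual rotation number.

Relying on the work of Douady and Yoccoz [7] on automorphic measures, Navas and Triestino [13] proved that a minimal $C^2$ diffeomorphism has no invariant distribution of order one other than the multiples of its invariant measure. They also observed that a fundamental domain produces further invariant distributions. Their observation now applies in Hölder classes.

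**Corollary 2.4.** *Let $f$ be a diffeomorphism given by Theorem 2.1 with $d=1$, or by Theorem 2.2. The continuous linear forms $L$ on $C^1(\mathbf T)$ such that $L(u\circ f)=L(u)$ for all $u$ form a space of infinite dimension.*

Both theorems are proved by successive approximations, in the spirit of Anosov and Katok [1]. Section 3 gives a criterion for a limit of actions to be minimal and to have a fundamental domain. In Section 4 we apply it to Denjoy examples. We cut their wandering intervals into small pieces and, after a smooth change of coordinates, move these pieces to distinct orbits of the rotation. In Section 5 we apply it to smooth diffeomorphisms with an arc of periodic points, whose renormalization can be prescribed at an arbitrarily small cost. The results stated above are deduced in Section 6.

## 3. Limits of actions with large wandering sets

Let $\eta$ be a modulus. We say that a sequence of actions converges *$\eta$-boundedly* if it converges for $\operatorname{dist}_1$ and the seminorms $[\,\cdot\,]_\eta$ of the derivatives of the generators remain bounded. Note that $\eta(ct)\le\max(1,c)\,\eta(t)$ for $c>0$, and that $\eta(t)\ge\eta(1)t$ for $t\le1$.

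**Lemma 3.1.** *Let $\eta$ and $\omega$ be moduli with $\eta(t)=o(\omega(t))$ as $t$ tends to $0$. If $(f_k)$ converges $\eta$-boundedly to $f$ and $H$ is a smooth diffeomorphism, then $\operatorname{dist}_\omega(Hf_kH^{-1},HfH^{-1})$ tends to $0$.*

*Proof.* It is enough to treat one generator. The formula
$$D(Hf_kH^{-1})=\Big(\frac{DH\circ f_k}{DH}\,Df_k\Big)\circ H^{-1}$$
shows that the conjugates also converge $\eta$-boundedly. Put $\varphi_k=D(Hf_kH^{-1})-D(HfH^{-1})$. For every $t_0>0$, we have
$$[\varphi_k]_\omega\le[\varphi_k]_\eta\sup_{0<t\le t_0}\frac{\eta(t)}{\omega(t)}+\frac{2\sup|\varphi_k|}{\omega(t_0)}.$$
We let $k$ tend to infinity, then $t_0$ tend to $0$. ∎

For $0<\varepsilon<1$, an action is called *$\varepsilon$-minimal* if every orbit meets every open arc of length $\varepsilon$. This property is open for $\operatorname{dist}_1$. Indeed, it means that the open sets $\{(x,y):f^n(x)\in(y,y+\varepsilon)\}$ cover $\mathbf T^2$. By compactness, finitely many of them cover $\mathbf T^2$ with a uniform margin.

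Throughout, $|n|=|n_1|+\dots+|n_d|$ for $n$ in $\mathbf Z^d$.

**Proposition 3.2.** *Let $\mathcal D$ be a set of pairs $(f,A)$, where $f$ is an action of $\mathbf Z^d$ of class $C^{1+\omega}$ and $A$ is wandering for $f$. Assume that, for every $(f,A)$ in $\mathcal D$ and every $\varepsilon$ in $(0,1)$, there is a pair $(f',A')$ in $\mathcal D$ such that*
$$\operatorname{dist}_\omega(f,f')<\varepsilon,\qquad\lambda(A\setminus A')<\varepsilon, \tag{3.1}$$
$$f'\ \text{is $\varepsilon$-minimal}, \tag{3.2}$$
$$\lambda\Big(\bigcup_n f'^{\,n}(A')\Big)>1-\varepsilon. \tag{3.3}$$
*Then every action occurring in $\mathcal D$ is a limit, for $\operatorname{dist}_\omega$, of minimal actions of class $C^{1+\omega}$ having a fundamental domain.*

*Proof.* Let $(f_0,A_0)$ be in $\mathcal D$. Take $0<\varepsilon_1\le1/2$ so small that the derivatives of the generators of $f_0$ exceed $2\varepsilon_1$ everywhere. For $k\ge1$, given $(f_{k-1},A_{k-1})$ and $\varepsilon_k$, let $(f_k,A_k)$ be the pair provided by the assumption. Choose a compact set $B_k\subset A_k$ and an integer $N_k\ge k$ with
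$$\lambda(A_k\setminus B_k)<\varepsilon_k,\qquad\sum_{|n|\le N_k}\int_{B_k}Df_k^n\,d\lambda>1-\varepsilon_k.$$
There is $\rho_k>0$ such that every action $f$ with $\operatorname{dist}_1(f,f_k)\le\rho_k$ has the following three properties.

(a) It is $\varepsilon_k$-minimal.

(b) The sets $f^n(B_k)$, $|n|\le N_k$, are pairwise disjoint.

(c) We have $\sum_{|n|\le N_k}\lambda(f^n(B))>1-\varepsilon_k$ for every Borel set $B\subset B_k$ with $\lambda(B_k\setminus B)\le\rho_k$.

We set $\varepsilon_{k+1}=\min(\varepsilon_k/2,\rho_k/4)$ and continue.

The generators of $f_k$ converge to commuting maps of class $C^{1+\omega}$, which are diffeomorphisms by the choice of $\varepsilon_1$. The limit action $f$ satisfies $\operatorname{dist}_\omega(f,f_k)\le2\varepsilon_{k+1}$ for $k\ge0$. Hence (a), (b) and (c) hold for every $k\ge1$. By (a), the action $f$ is minimal. Put
$$A=\bigcup_{k\ge1}\ \bigcap_{j\ge k}B_j.$$
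Any two points of $A$ lie in $B_k$ for all large $k$, so $A$ is wandering by (b). Since $\lambda(B_j\setminus B_{j+1})\le2\varepsilon_{j+1}$, we have $\lambda(B_k\setminus A)\le4\varepsilon_{k+1}\le\rho_k$. By (c), the iterates of $A$ cover a set of full measure. Finally, $\operatorname{dist}_\omega(f,f_0)\le2\varepsilon_1$, and $\varepsilon_1$ is arbitrarily small. ∎

**Lemma 3.3.** *A minimal action which has a fundamental domain has one which is a Cantor set.*

*Proof.* Fix a point $x_0$ and remove its orbit from the given domain. Up to a null set, what remains is a disjoint union of compact sets $K_j$, $j\ge1$. These are totally disconnected, since they avoid a dense set.

By minimality, $K_j$ can be split into finitely many compact pieces, each of which is sent by some $f^n$ to within distance $1/j$ of $x_0$. These images, together with $x_0$, form a compact fundamental domain. It has empty interior, again by minimality. By the Cantor–Bendixson theorem, it becomes a Cantor set after removal of a countable subset. ∎

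## 4. Splitting the wandering intervals of a Denjoy example

In this section, $\alpha=(\alpha_1,\dots,\alpha_d)$ and $\omega$ are as in Theorem 2.1. We first choose the modulus $\eta$ to be used in Lemma 3.1.

**Lemma 4.1.** *There is a modulus $\eta\le1/4$ with $\eta(t)=o(\omega(t))$ as $t$ tends to $0$, and such that*
$$J(\ell):=\int_0^\ell\frac{dt}{\eta(t)^d}$$
*is finite for every $\ell>0$.*

*Proof.* For $c>0$, put $w_c(t)=\min(1/\omega(t),c/t)$. This function is non-increasing, and $t\,w_c(t)$ is non-decreasing. By (2.1), the monotonic quotient $t/\omega(t)$ tends to $0$ with $t$, so $w_c=1/\omega$ near $0$. By dominated convergence, $w_c$ tends to $0$ in $L^d(0,1)$ as $c$ tends to $0$.

Choose a summable sequence $(c_k)$ of positive numbers such that the $L^d$ norms of the $w_{c_k}$ are summable. Then $\eta=\min\big(1/4,\,1/\sum_kw_{c_k}\big)$ has the required properties. ∎

We shall use the following remark. Suppose that $\varphi$ is constant outside a union of disjoint open intervals, and has seminorm at most $C$ on the closure of each of them. Then
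$$[\varphi]_\eta\le2C. \tag{4.1}$$
To see this, compare $\varphi(x)$ and $\varphi(y)$ with the values of $\varphi$ at endpoints lying between $x$ and $y$.

**Definition 4.2.** *A chain is a sequence of smooth increasing diffeomorphisms $\gamma_s:[0,\ell_s]\to[0,\ell_{s+1}]$, $s\ge0$, each having derivative $1$ near both endpoints, such that the numbers*
$$\|\gamma_s\|:=[D\gamma_s]_\eta+[D\gamma_s^{-1}]_\eta$$
*are bounded and the mass $\sum_{n\in\mathbf Z^d}\ell_{|n|}$ is finite.*

The next lemma is a version of the classical choice of lengths in Denjoy examples; compare with [5, 10].

**Lemma 4.3 (standard chain).** *For every $\ell>0$, there is a chain with $\ell_0=\ell$, with decreasing lengths, and with $\|\gamma_s\|$ bounded by an absolute constant, such that*
$$\sum_{s\ge0}(N+s)^{d-1}\ell_s\le C_d\Big((N^d\ell)^{1-1/d}J(\ell)^{1/d}+J(\ell)\Big),\qquad N\ge1. \tag{4.2}$$
*Here, $C_d$ depends only on $d$.*

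*Proof.* Fix a smooth function $\zeta$ with compact support in $(0,1)$, with values in $[0,2]$ and with integral $1$. Set
$$\ell_{s+1}=\ell_s(1-\eta(\ell_s)),\qquad\gamma_s(0)=0,\qquad D\gamma_s(x)=1-\eta(\ell_s)\,\zeta(x/\ell_s).$$
The lengths decrease to $0$, and $1/2\le D\gamma_s\le1$. Since $\eta(\ell_s)\,t/\ell_s\le\eta(t)$ for $t\le\ell_s$, we get $[D\gamma_s]_\eta\le\sup|D\zeta|$. The bound for $\|\gamma_s\|$ follows.

By Hölder's inequality,
$$\sum_s\ell_s=\sum_s\frac{\ell_s-\ell_{s+1}}{\eta(\ell_s)}\le\int_0^\ell\frac{dt}{\eta(t)}\le\ell^{1-1/d}J(\ell)^{1/d}.$$
Similarly, for $\ell_{j+1}\le t\le\ell_j$, we have $t/2\le\ell_{j+1}$, whence
$$j+1=\sum_{s\le j}\frac{\ell_s-\ell_{s+1}}{\ell_s\eta(\ell_s)}\le\int_{t/2}^\ell\frac{du}{u\,\eta(u)}.$$
Hardy's inequality (Theorem 328 of [8]; an equality when $d=1$) states that $\int_0^\infty\big(\int_t^\infty w(u)\,du/u\big)^d\,dt\le d^d\int_0^\infty w^d$ for $w\ge0$. It gives
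$$\sum_s(s+1)^{d-1}\ell_s\le\sum_j(j+1)^d(\ell_j-\ell_{j+1})\le\int_0^\ell\Big(\int_{t/2}^\ell\frac{du}{u\,\eta(u)}\Big)^ddt\le2d^dJ(\ell).$$
These two estimates imply (4.2). The mass is finite, since the number of $n$ with $|n|=s$ is of order $s^{d-1}$ for $s\ge1$. ∎

A *configuration* consists of finitely many chains $(\gamma_{i,s})_{s\ge0}$, $1\le i\le k$, with lengths $\ell_{i,s}$, together with points $\theta_1,\dots,\theta_k$ of $\mathbf T$. These points are allowed to coincide. We associate an action with it as follows.

Order the pairs $(i,n)$, $n\in\mathbf Z^d$, according to the representative of $\theta_i+n\cdot\alpha$ in $[0,1)$, and according to $i$ in case of equality. The resulting cyclic order is invariant under the translations $(i,n)\mapsto(i,n+m)$.

Let $L$ be the sum of the masses. Let $I_{i,n}$ be the open arc of $\mathbf R/L\mathbf Z$ of length $\ell_{i,|n|}$ whose left endpoint is the sum of the lengths attached to the preceding pairs. These arcs are disjoint, and their union has full measure.

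Put $\Gamma_{i,s}=\gamma_{i,s-1}\circ\dots\circ\gamma_{i,0}$. Identifying $I_{i,n}$ with $(0,\ell_{i,|n|})$ by a translation, define
$$g^m=\Gamma_{i,|n+m|}\circ\Gamma_{i,|n|}^{-1}:\ I_{i,n}\longrightarrow I_{i,n+m}.$$
For $m=e_j$, this map is some $\gamma_{i,s}$ or its inverse on each arc. Extend its derivative by $1$ outside the arcs. By (4.1), we get a positive function with seminorm at most $2\sup\|\gamma_{i,s}\|$.

Since the cyclic order is preserved, the integral of this function between the left endpoints of two arcs is the length between the left endpoints of their images. Its integral over the circle is $L$. Hence $g^{e_j}$ extends to a diffeomorphism of class $C^{1+\eta}$, and these extensions commute by density.

After rescaling by $1/L$, we obtain an action $g$ on $\mathbf T$. We keep the names $I_{i,n}$ for the rescaled arcs. The set
$$U=I_{1,0}\cup\dots\cup I_{k,0}$$
is a fundamental domain for $g$.

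The map sending $I_{i,n}$ to $\theta_i+n\cdot\alpha$ is monotonic and has dense image. It therefore extends to a continuous monotonic map $\pi$ of degree one, with $\pi\circ g^m=\pi+m\cdot\alpha$. Thus $g^{e_j}$ has rotation number $\alpha_j$.

We call the configuration *separated* if the points $\theta_i+n\cdot\alpha$ are all distinct. In that case,
$$\text{an open arc which misses an orbit of $g$ lies in some } I_{i,n}. \tag{4.3}$$
Indeed, $\pi$ sends every orbit to a dense set, so it is constant on such an arc. The arc then meets at most one of the $I_{i,n}$, and the union of these is dense.

**Lemma 4.4 (continuity).** *Let $\mathcal C$ and $\mathcal C_1,\mathcal C_2,\dots$ be configurations with the same number of chains. Assume the following.*

*(i) Each map $\gamma_{i,s}$ of $\mathcal C_j$ equals that of $\mathcal C$ for large $j$.*

*(ii) The total mass of $\mathcal C_j$ tends to that of $\mathcal C$.*

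*(iii) The numbers $\|\gamma_{i,s}\|$ are bounded uniformly in $i$, $s$ and $j$.*

*(iv) Any two pairs $(i,n)$, $(i',n')$ are ordered in $\mathcal C_j$ as in $\mathcal C$ for large $j$.*

*Then the endpoints of each arc $I_{i,n}$ converge to those given by $\mathcal C$, and the actions converge $\eta$-boundedly to the action of $\mathcal C$.*

*Proof.* By (i) and (ii), the families of lengths $(\ell_{i,|n|})_{i,n}$ converge in $\ell^1$. Together with (iv), this gives the convergence of the endpoints. The generators and their derivatives then converge pointwise on the dense set $\bigcup I_{i,n}$. By (iii) and (4.1), the derivatives have bounded seminorms. They are thus equicontinuous, and the convergence is uniform. ∎

Let $\mathcal D_\alpha$ be the set of pairs $(HgH^{-1},H(U))$, where $g$ and $U$ come from a configuration and $H$ is a smooth diffeomorphism.

**Proposition 4.5.** *The set $\mathcal D_\alpha$ satisfies the assumption of Proposition 3.2.*

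*Proof.* Condition (3.3) holds for every pair in $\mathcal D_\alpha$. Let $(f,A)=(HgH^{-1},H(U))$ come from a configuration $\mathcal C$ with $k$ chains and total mass $L$, and let $0<\varepsilon<1$.

Divide each interval $[0,\ell_{i,0}]$ into $m$ equal pieces. Since $\ell_{i,s}$ tends to $0$, we can fix $m$ so large that the images of these pieces under all the maps $\Gamma_{i,s}$ have length less than
$$\varepsilon_0=\frac{\varepsilon L}{4\sup DH}.$$

We first modify the remote part of the chains. For $N\ge1$, define a configuration $\mathcal C_N$ as follows. Keep the points $\theta_i$ and the maps $\gamma_{i,s}$ with $s<N$. The interval $[0,\ell_{i,N}]$ is divided into $m$ pieces, the images of the previous ones under $\Gamma_{i,N}$. Start a standard chain from each of these pieces, and juxtapose the $m$ chains to define the maps $\gamma_{i,s}$ for $s\ge N$.

Every interval of $\mathcal C_N$ is thus divided into $m$ pieces of length less than $\varepsilon_0$, and the maps respect these divisions. By (4.1), the numbers $\|\gamma_{i,s}\|$ are bounded independently of $N$.

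Since $\mathcal C$ has finite mass, $N^d\sum_i\ell_{i,N}$ tends to $0$ along some sequence of integers $N$. Along that sequence, (4.2) shows that the levels $s\ge N$ contribute $o(1)$ to the mass of $\mathcal C_N$. Lemma 4.4 therefore applies. Let $g_N$ and $U_N$ be associated with $\mathcal C_N$. By Lemma 3.1, we can fix $N$ such that $\mathcal C_N$ has total mass at least $L/2$ and
$$\operatorname{dist}_\omega(f,Hg_NH^{-1})<\varepsilon/2,\qquad\lambda(A\setminus H(U_N))<\varepsilon/2. \tag{4.4}$$
On the circle $\mathbf T$, the image under $H$ of every piece has length less than $\varepsilon/2$.

Next, we change coordinates so that the pieces become independent chains. From now on, $\gamma_{i,s}$ and $I_{i,n}$ refer to $\mathcal C_N$. For $s\ge N$, let $h_{i,s}$ be the identity. For $s<N$, choose a smooth diffeomorphism $h_{i,s}$ of $[0,\ell_{i,s}]$ which is the identity near the endpoints, fixes the interior division points, and near each of them differs from $\Gamma_{i,N}\circ\Gamma_{i,s}^{-1}$ by a constant.

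The maps
$$h_{i,s+1}\circ\gamma_{i,s}\circ h_{i,s}^{-1}$$
respect the divisions and have derivative $1$ near every division point. Their restrictions to the pieces therefore form $km$ chains. Number these lexicographically, and attach the point $\theta_i$ to the $m$ chains coming from the $i$-th one. We get a configuration $\mathcal C'$, with action $g'$ and fundamental domain $U'$, whose arcs are the interiors of the pieces.

Let $H'$ be equal to $h_{i,|n|}^{-1}$ on $I_{i,n}$ and to the identity elsewhere. It differs from the identity only on compact subsets of finitely many arcs, so it is a smooth diffeomorphism. It preserves every piece, and
$$g_N=H'g'H'^{-1}.$$
Moreover, $H'(U')=U'$ differs from $U_N$ by a finite set.

Finally, we separate the pieces. Let $\theta'_1,\dots,\theta'_{km}$ be the points of $\mathcal C'$. For $\tau>0$, replace $\theta'_j$ by $\theta'_j+j\tau$, without changing the chains. The new configuration is separated for all but countably many $\tau$, and we consider only such values. Let $g_\tau$ and $U_\tau$ be associated with it.

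As $\tau$ tends to $0$, any two indices are eventually ordered as in $\mathcal C'$, because ties in $\mathcal C'$ are broken according to $j$. Thus Lemma 4.4 applies again. Put
$$f'=(HH')\,g_\tau\,(HH')^{-1},\qquad A'=HH'(U_\tau).$$
As $HH'$ does not depend on $\tau$, Lemma 3.1 and (4.4) give (3.1) for small $\tau$.

The lengths of the arcs of the new configuration do not depend on $\tau$. Hence, apart from a fixed finite number of arcs, their images under $HH'$ have length less than $\varepsilon$. The remaining images converge to arcs of length less than $\varepsilon/2$. By (4.3), the action $f'$ is $\varepsilon$-minimal for small $\tau$. ∎

## 5. Diffeomorphisms with an arc of periodic points

In this section $d=1$ and $\omega$ is as in Theorem 2.2. Bounded convergence refers to the modulus $\eta(t)=t$. By Lemma 3.1, it implies convergence for $\operatorname{dist}_\omega$.

Let $\mathcal P$ be the set of smooth diffeomorphisms whose periodic points form a non-empty finite union of disjoint closed arcs, of lengths in $(0,1)$, permuted transitively.

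**Lemma 5.1.** *For every $\kappa$ in $(0,1)$, there is a $\kappa$-minimal element of $\mathcal P$ having a wandering set of measure greater than $1-\kappa$.*

*Proof.* Take an integer $k>2/\kappa$. Let $R$ be the rotation by $1/k$, and put $\Delta_j=[j/k,(j+1)/k]$. Let $\gamma$ be a smooth diffeomorphism commuting with $R$, whose fixed points are exactly the points of the left halves of the $\Delta_j$. Then $g_0=R\gamma$ lies in $\mathcal P$ and permutes the $\Delta_j$ cyclically.

Choose disjoint closed arcs $B_0,\dots,B_{k-1}$ inside a wandering arc contained in the interior of $\Delta_0$. The union of the arcs $g_0^j(B_j)$ is wandering. Let $H$ be a smooth diffeomorphism which preserves each $\Delta_j$ and sends $g_0^j(B_j)$ to an arc of length greater than $(1-\kappa)/k$. Then $Hg_0H^{-1}$ has the required properties, since each of its orbits meets every $\Delta_j$. ∎

Fix $f$ in $\mathcal P$, a wandering set $A$ for $f$, and $\varepsilon$ in $(0,1)$. Let $F$ be a lift of $f$, with rotation number $p/q$ in lowest terms, and put $T(x)=x+1$. The periodic arcs lift to intervals $P_i$, $i\in\mathbf Z$, numbered in increasing order, with
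$$F(P_i)=P_{i+p},\qquad T(P_i)=P_{i+q}.$$
Let $W_i$ be the open interval between $P_i$ and $P_{i+1}$. Choose integers $r,r'$ with $rp+r'q=1$ and $0\le r<q$, and set
$$G=T^{-p}F^q,\qquad E=T^{r'}F^r. \tag{5.1}$$
The maps $F$ and $T$ define an action of $\mathbf Z^2$ on $\mathbf R$, and $(G,E)$ corresponds to another basis of $\mathbf Z^2$. We have $E(P_i)=P_{i+1}$, and the fixed set of $G$ is $\bigcup P_i$. Since $E$ commutes with $G$, the sign of $G-\mathrm{id}$ is the same on all the $W_i$. Conjugating by $x\mapsto-x$ if necessary, we assume that $G\ge\mathrm{id}$.

Take $a$ in $W_0$, put $U=[a,G(a))$, and identify $U$ with its projection to $\mathbf T$. It meets every non-periodic orbit of $f$ exactly once. Choose $N\ge q$ so large that the compact set
$$K=\bigcup_{|n|\le N}f^n(\overline U)$$
satisfies
$$\lambda(A\setminus K)<\varepsilon/2,\qquad G(x)-x<\varepsilon/4\ \text{ if $x$ does not project into $K$}. \tag{5.2}$$

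The sets $A_n=U\cap f^{-n}(A)$ are pairwise disjoint. Hence, if a diffeomorphism $f'$ agrees with $f$ on $K$ and if $B\subset U$ is wandering for $f'$, then
$$A'=\bigcup_{|n|\le N}f^n(A_n\cap B) \tag{5.3}$$
is wandering for $f'$. Furthermore, there is $\kappa_1>0$, independent of $f'$ and $B$, such that $\lambda(A\setminus A')<\varepsilon$ as soon as $\lambda(U\setminus B)<\kappa_1$.

Fix a smooth $1$-periodic function $\beta$ with values in $[0,1]$, equal to $1$ on $P_0$, and vanishing on the lift of $K$ and on every $P_i$ with $i$ not divisible by $q$. We consider perturbations
$$F'=F\circ\psi,\qquad\mathrm{id}\le\psi\le\mathrm{id}+\beta,$$
where $\psi$ is a smooth diffeomorphism of $\mathbf R$ commuting with $T$. Let $f'$ be the projection of $F'$, and define $G'$ and $E'$ from $F'$ as in (5.1).

Then $f'=f$ on $K$, so $G'=G$ on $U$ and $E'=E$ on $E^{-1}(U)$. By monotonicity, $G'\ge G$, and
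$$G'(x)=x\iff G(x)=x\ \text{ and $\psi$ fixes } x,F(x),\dots,F^{q-1}(x). \tag{5.4}$$
Since $\psi$ is the identity on $P_{ip}$ for $0<i<q$, we also have
$$G'(x)=\psi(x)\quad\text{when $\psi(x)$ lies in }P_0. \tag{5.5}$$

If $G'$ has no fixed point, then $E'$ induces a diffeomorphism of the circle $\mathbf R/G'$. This is the renormalization used by Yoccoz [15]. The next lemma shows that it can be prescribed. Spreading a correction over many fundamental intervals is a known way of modifying the Mather invariant in the $C^1$ topology; see [2]. Here the periodic arc allows us to do so with bounded second derivatives.

**Lemma 5.2 (prescribed renormalization).** *For every small $t>0$, there are smooth diffeomorphisms $f_t$ of $\mathbf T$ and $\Phi_1$ of $\mathbf R$ with the following properties. As $t$ tends to $0$, $f_t$ tends to $f$ in the $C^2$ topology. For every smooth diffeomorphism $g$ of $\mathbf T$, there is a sequence of maps $\psi$, with $\mathrm{id}\le\psi\le\mathrm{id}+t\beta$, such that*

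*(i) the diffeomorphisms $f'$ converge boundedly to $f_t$;*

*(ii) for each of them, some smooth diffeomorphism $\Phi$ of $\mathbf R$, equal to $\Phi_1$ on $U$, conjugates $G'$ to $T$ and $E'^{-1}$ to a lift of $g$.*

*Proof.* After moving the origin, we may assume that the interior of $P_0$ contains $Q=[0,7b]$, for some $b>0$. Let $F_1,G_1,E_1$ correspond to $\psi=\mathrm{id}+t\beta$, and put $\Lambda=W_{-1}\cup P_0\cup W_0$.

For $0<i<q$, the closure of $F^i(\Lambda)$ is disjoint from $Q+\mathbf Z$. We take $t<b$ so small that the same holds for $F_1^i(\Lambda)$, that $Q+t\subset P_0$, and that $\mathrm{id}+t\beta$ is a diffeomorphism.

By (5.4) and (5.5), we have $G_1>\mathrm{id}$ on $\mathbf R$ and $G_1(x)=x+t$ on $Q$. Hence the function $x/t$ on $[0,7b+t]$ extends uniquely to a smooth diffeomorphism $\Phi_1$ of $\mathbf R$ with $\Phi_1\circ G_1=\Phi_1+1$. The map $\Phi_1E_1^{-1}\Phi_1^{-1}$ commutes with $T$. We can therefore choose a smooth diffeomorphism $h$ of $\mathbf R$, commuting with $T$, such that
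$$h\circ\Phi_1E_1^{-1}\Phi_1^{-1}\ \text{ is a lift of } g. \tag{5.6}$$

We now slow down the motion in the middle of $Q$, and insert $h$ there. Let $\sigma$ and $\chi$ be smooth functions from $\mathbf R$ to $[0,1]$ such that

- $\sigma=1$ on $[2b,5b]$ and $\sigma=0$ outside $[b,6b]$;
- $\chi=1$ on $(-\infty,3b]$ and $\chi=0$ on $[4b,+\infty)$.

For $0\le\delta<t$, let $X_\delta$ be the time-one map of the vector field $v_\delta=t(1-\sigma)+\delta\sigma$. It equals $\mathrm{id}+t$ outside $[b-t,6b]$.

For $\delta>0$, let $S$ be the primitive of $1/v_\delta$ which equals $x/t$ for $x\ge6b$. Then $S\circ X_\delta=S+1$, and $S(x)=x/t-M$ for $x\le b$. The number $M$ depends continuously on $\delta$ and tends to infinity as $\delta$ tends to $0$. We let $\delta$ tend to $0$ along values for which $M$ is an integer.

Put $u=h-\mathrm{id}$, a periodic function, and
$$\Psi=S+\chi\cdot(u\circ S).$$
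We have $1+\chi\cdot(Du\circ S)\ge\min(1,\min Dh)>0$, and $DS=1/\delta$ on the support of $D\chi$. So $\Psi$ is a diffeomorphism of $\mathbf R$ for small $\delta$. Set
$$Y=\Psi^{-1}\circ T\circ\Psi.$$
Then $Y>\mathrm{id}$. Since $\Psi=h\circ S$ to the left of $3b$ and $\Psi=S$ to the right of $4b$, we have $Y=X_\delta$ outside $[3b-\delta,4b]$.

To estimate $Y$ on that interval, write $S(x)=x/\delta+c$ on $[2b,5b]$. There $\Psi=\Theta\circ S$, where
$$\Theta(y)=y+\chi(\delta(y-c))\,u(y).$$
The derivatives of orders $1,2,3$ of $\Theta$ and of $\Theta^{-1}$ are bounded uniformly for small $\delta$. Moreover, $\Theta(y)+1=\Theta(y+1)+e(y)$, where
$$e(y)=\big(\chi(\delta(y-c))-\chi(\delta(y+1-c))\big)\,u(y)$$
is $O(\delta)$ in the $C^2$ norm. Consequently,
$$\Theta^{-1}(\Theta(y)+1)-(y+1)=e(y)\int_0^1(D\Theta^{-1})\big(\Theta(y+1)+z\,e(y)\big)\,dz$$
is also $O(\delta)$ in the $C^2$ norm. Returning to the variable $x$, we get, on $[3b-\delta,4b]$,
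$$Y(x)=x+\delta+O(\delta^2),\qquad DY(x)=1+O(\delta),\qquad D^2Y(x)=O(1).$$
The implied constants depend on $h$, but not on $\delta$. Thus $Y\le\mathrm{id}+t$ for small $\delta$, and $Y$ tends to $X_0$ in the $C^1$ topology, with bounded second derivatives.

Let $\psi$ commute with $T$, be equal to $Y$ on $Q$, and be equal to $\mathrm{id}+t\beta$ outside $Q+\mathbf Z$. Let $f_t$ be the perturbation of $f$ obtained in the same way with $X_0$ in place of $Y$. It does not depend on $g$, it tends to $f$ in the $C^2$ topology as $t$ tends to $0$, and (i) holds.

It remains to check (ii). By (5.4) and (5.5), we have $G'>\mathrm{id}$ on $\mathbf R$ and $G'=Y$ on $Q$. By the choice of $t$, we have $G'=G_1$ on $\Lambda\setminus Q$. Let $\Phi$ be the smooth diffeomorphism of $\mathbf R$ which equals $\Psi$ on $[0,7b+t]$ and satisfies $\Phi\circ G'=\Phi+1$.

On $[6b,7b+t]$ we have $\Phi=\Phi_1$, and on $[0,t]$ we have $\Phi=h\circ\Phi_1-M$. The functional equations propagate these identities inside $\Lambda$, to the right and to the left respectively. Hence
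$$\Phi=\Phi_1\ \text{ on } W_0,\qquad\Phi=h\circ\Phi_1-M\ \text{ on } W_{-1}.$$
Now $U\subset W_0$, and $E'^{-1}=E_1^{-1}=E^{-1}$ on $U$, with values in $W_{-1}$. Therefore
$$\Phi E'^{-1}\Phi^{-1}=h\circ\Phi_1E_1^{-1}\Phi_1^{-1}-M$$
on $\Phi_1(U)$, which is a half-open interval of length $1$. Both sides commute with $T$, so they agree everywhere. By (5.6), this proves (ii). ∎

**Proposition 5.3.** *The set of pairs $(f,A)$, with $f$ in $\mathcal P$ and $A$ wandering for $f$, satisfies the assumption of Proposition 3.2.*

*Proof.* We first obtain (3.1) and (3.2). Fix $t$ so small that $\operatorname{dist}_\omega(f,f_t)<\varepsilon/2$ and that $G'-G<\varepsilon/4$ whenever $\psi\le\mathrm{id}+t\beta$. This fixes $\Phi_1$. Let $g$ be given by Lemma 5.1, for a number $\kappa$ to be chosen below. By Lemmas 5.2 and 3.1, there is a perturbation $f'$ satisfying (ii) of Lemma 5.2 and $\operatorname{dist}_\omega(f,f')<\varepsilon$.

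Up to a change of basis, $\Phi$ conjugates the action of $\mathbf Z^2$ generated by $F'$ and $T$ to the action generated by $T$ and a lift of $g$. In both actions, the points with non-trivial stabilizer are the lifts of the periodic points. For $g$, they form a locally finite union of disjoint compact intervals of positive length, permuted transitively. The same is then true for $f'$, so $f'$ lies in $\mathcal P$.

Let $B$ be the set of $x$ in $U$ such that $\Phi_1(x)$ projects into the wandering set of $g$. Its images under $\mathbf Z^2$ are pairwise disjoint, so $B$ is wandering for $f'$. Since $\Phi_1$ does not depend on $g$, we have $\lambda(U\setminus B)<\kappa_1$ if $\kappa$ is small. The set $A'$ in (5.3) then satisfies (3.1).

Suppose that an interval $(y,y+\varepsilon)$ misses the lift of an orbit of $f'$. For every real $x$, the interval $[x,G'(x))$ meets this lift. Hence $G'(x)-x>\varepsilon/2$ for all $x$ in $(y,y+\varepsilon/2)$. By (5.2), this last interval projects into $K$. Its projection therefore contains a subarc of some $f^n(U)$, $|n|\le N$, of length at least $\varepsilon/(8N+4)$.

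Pull this subarc back to $U$ by $f^n=f'^{\,n}$, and apply $\Phi_1$. We obtain an arc which misses an orbit of $g$, and whose length is bounded from below independently of $g$. This is impossible if $\kappa$ is small. Thus (3.2) holds.

We next obtain (3.1) and (3.3), starting again from an arbitrary pair $(f,A)$. Let $P'$ be a compact interval of positive length in the interior of $P_0$, so short that its orbit under $f$ has measure less than $\varepsilon$. Let $\beta_1$ be a smooth $1$-periodic function with values in $[0,1]$, vanishing exactly on $P'+\mathbf Z$. Take $\psi=\mathrm{id}+t\beta\beta_1$, with $t>0$ so small that $\psi$ is a diffeomorphism and $\operatorname{dist}_\omega(f,f')<\varepsilon$.

By (5.4), the periodic set of $f'$ is the orbit of $P'$ under $f$, so $f'$ lies in $\mathcal P$. Since $G'(a)=G(a)$, the set $U$ meets every non-periodic orbit of $f'$ exactly once. Take the set (5.3) with $B=U$, and add to it the points of $U$ whose orbit under $f'$ does not meet it. We get a wandering set satisfying (3.1) and (3.3).

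To conclude, apply the first construction with $\varepsilon/2$. Then apply the second one to the resulting pair, with a parameter less than $\varepsilon/2$ and small enough to preserve $\varepsilon$-minimality. ∎

## 6. Proofs of the results of Section 2

*Proof of Theorem 2.1.* For $N\ge1$, let $1/\ell$ be the number of $n$ in $\mathbf Z^d$ with $|n|\le N$. Consider the configuration with a single chain, made of $N$ copies of the identity of $[0,\ell]$ followed by the standard chain.

As $N$ tends to infinity, $N^d\ell$ stays bounded, so the mass tends to $1$ by (4.2). The derivatives of the generators tend uniformly to $1$, with bounded seminorms $[\,\cdot\,]_\eta$, and the rotation numbers are $\alpha_1,\dots,\alpha_d$. These actions therefore converge $\eta$-boundedly to the action by rotations. By Lemma 3.1, they converge for $\operatorname{dist}_\omega$.

By Propositions 4.5 and 3.2, each of them is a limit, for $\operatorname{dist}_\omega$, of minimal actions with a fundamental domain. The latter are constructed as limits of actions occurring in $\mathcal D_\alpha$, so their generators have rotation numbers $\alpha_1,\dots,\alpha_d$. Lemma 3.3 provides the Cantor set. ∎

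*Proof of Theorem 2.2.* Let $R$ be the rotation by $p/q$, in lowest terms. There are smooth diffeomorphisms $\gamma$, arbitrarily close to the identity in the $C^2$ topology and commuting with $R$, whose fixed set is the orbit of $[0,1/(2q)]$ under $R$. The maps $R\gamma$ lie in $\mathcal P$. Hence every rotation is a limit of elements of $\mathcal P$ for $\operatorname{dist}_\omega$. We conclude by Propositions 5.3 and 3.2, starting with the empty wandering set, and by Lemma 3.3. ∎

*Proof of Corollary 2.3.* If (iii) holds, a diffeomorphism of class $C^{1+\omega}$ has a Lipschitz derivative, and (i) follows from the theorem of Katok and Herman. A wandering set of positive measure can be split into two parts of positive measure, which generate disjoint invariant sets. So (i) implies (ii). If (iii) fails, the monotonic quotient $\omega(t)/t$ tends to infinity, and Theorem 2.2 shows that (ii) fails. ∎

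*Proof of Corollary 2.4.* Let $A$ be a fundamental domain. Since
$$\int_A\ \sum_{n\in\mathbf Z}Df^n\,d\lambda=1,$$
the measure $\nu_x=\sum_nDf^n(x)\,\delta_{f^n(x)}$ is finite for almost every $x$ in $A$. For such $x$, put $L_x(u)=\int Du\,d\nu_x$. The chain rule gives
$$L_x(u\circ f)=\sum_nDf^{n+1}(x)\,Du(f^{n+1}(x))=L_x(u).$$

Suppose that a finite linear combination of the $L_x$ vanishes. The same combination of the $\nu_x$ annihilates all continuous functions of mean zero, so it is a multiple of $\lambda$. Being atomic, it is zero. Since distinct points of $A$ have disjoint orbits, all the coefficients vanish. ∎
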